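# Convex spherical cubes and the sharp constant in the cubical foam problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $n$ there is a convex body of surface area $O(\sqrt n)$ whose $\mathbb Z^n$-translates tile $\mathbb R^n$. This order is optimal, and it answers a question of Braverman–Minzer and Naor–Regev. The best previous bound was $O(\sqrt{n\log n})$. We also prove that the least surface area of an arbitrary, not necessarily convex, $\mathbb Z^n$-tile is $(2\sqrt2\,\pi+o(1))\sqrt n$. This gives a negative answer to a question of Novaga and Song.

## 1. Introduction

A *tile* is a bounded Borel set $\Omega\subset\mathbb R^n$ whose $\mathbb Z^n$-translates partition $\mathbb R^n$ up to a null set. Every tile has volume 1. We write $\operatorname{Per}$ for De Giorgi's perimeter, which is the usual surface area for convex or piecewise smooth bodies. Define

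$$\mathsf A(n)=\inf\{\operatorname{Per}(\Omega):\Omega\text{ is a tile}\},\qquad \mathsf A_{\rm conv}(n)=\inf\{\operatorname{Per}(K):K\text{ is a convex tile}\}.$$

The isoperimetric inequality and the unit cube give

$$(\sqrt{2\pi e}-o(1))\sqrt n\le \mathsf A(n)\le \mathsf A_{\rm conv}(n)\le 2n .$$

### Previous results

Feige, Kindler and O'Donnell [FKO] connected $\mathsf A(n)$ with parallel repetition. Building on Raz's counterexample to strong parallel repetition [R], Kindler, O'Donnell, Rao and Wigderson [KORW] constructed "spherical cubes" showing that $\mathsf A(n)\le4\pi\sqrt n$. Alon and Klartag [AK] gave another proof. These tiles are not convex.

Braverman and Minzer [BM] showed that a natural restriction can destroy the phenomenon: for permutation-symmetric tiles the optimum is $\Theta(n/\sqrt{\log n})$. They asked what happens for convex tiles. Naor and Regev [NR] proved $\mathsf A_{\rm conv}(n)\le\sqrt n\,e^{O(\sqrt{\log n})}$ and asked whether $\mathsf A_{\rm conv}(n)=O(\sqrt n)$ [NR, Question 2].

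Recently Novaga and Song [NS] proved $\mathsf A_{\rm conv}(n)=O(\sqrt{n\log n})$. They also showed that if the lattice may be chosen freely, the best convex tile has $\sqrt2+o(1)$ times the surface area of a ball of equal volume. In particular $\mathsf A_{\rm conv}(n)\ge(\sqrt{4\pi e}-o(1))\sqrt n$. They asked whether convex $\mathbb Z^n$-tiles can attain the ratio $\sqrt2$ asymptotically [NS, Question 15].

### New results

**Theorem 1.** *There is a universal constant $C$ such that for every $n$ there is a centrally symmetric convex polytope $K\subset\mathbb R^n$ whose $\mathbb Z^n$-translates tile $\mathbb R^n$ and whose surface area is at most $C\sqrt n$. Hence $\mathsf A_{\rm conv}(n)=\Theta(\sqrt n)$.*

**Theorem 2.** *For every $n$ we have $\mathsf A(n)\le2\sqrt2\,\pi\sqrt n$, and*

$$\lim_{n\to\infty}\frac{\mathsf A(n)}{\sqrt n}=2\sqrt2\,\pi .$$

Thus the optimal ratio to the ball for $\mathbb Z^n$-tiles tends to $2\sqrt{\pi/e}=2.150\ldots>\sqrt2$. The question of Novaga and Song therefore has a negative answer, even without convexity.

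### The idea behind Theorem 1

Our tile is $A^{-1}V$, where $A$ has bounded operator norm and $V$ is the Voronoi cell of $A\mathbb Z^n$. Facets of $V$ that come from lattice vectors of length at least $c\sqrt n$ are harmless. The difficulty is that $A\mathbb Z^n$ has $n$ independent vectors of bounded length. We cannot remove the short vectors, so we make their facets small.

We start from a rectangular lattice. At each of $O(\log\log n)$ scales, we remove a small part $H_k$ of its quadratic form and restore it through a random map into a small block of finely spaced coordinates. Sparse vectors essentially keep their length. But a vector with enough nonzero coordinates can shed the restored part by rounding in the fine block. As a result, no point of $V$ is close to many "coordinate walls" at once. This step is in the spirit of the stability arguments for pseudogaps in disordered systems [ES]. The divergence theorem turns it into a bound on the area of the facets of short vectors.

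The random maps have large norm. We therefore choose $H_k$ to detect only slowly varying vectors, and pass to a lattice basis made of high-order finite differences. In this basis the norm is bounded.

Sections 2–4 prove Theorem 1. Sections 5–6, which are independent of them, prove Theorem 2. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $C,c$ for positive universal constants. A vector is *$N$-sparse* if it has at most $N$ nonzero coordinates.

## 2. An inequality for Voronoi facets

Let $\Lambda\subset\mathbb R^n$ be a full-rank lattice with Voronoi cell

$$V=\{x:|x|\le|x-v|\text{ for all }v\in\Lambda\}.$$

For $v\in\Lambda\setminus\{0\}$ put

$$F_v=V\cap(V+v),\qquad w_v=\frac{\mathcal H^{n-1}(F_v)}{2|v|\operatorname{vol}(V)} .$$

The facets of $V$ are the sets $F_v$ with $w_v>0$. The outer normal of such a facet is $v/|v|$, and $F_{-v}=F_v-v$. Sums over $v$ will range over $\Lambda\setminus\{0\}$. By definition,

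$$\frac{\operatorname{Per}(V)}{\operatorname{vol}(V)}=2\sum_vw_v|v|. \tag{1}$$

**Lemma 3.** *Let $X$ be uniform in $V$. For all $a\in\mathbb R^n$ and $t\ge0$,*

$$\sum_vw_v\,|\langle a,v\rangle|\,\big(|\langle a,v\rangle|-t\big)_+\le|a|^2\,\mathbb P\big(2|\langle a,X\rangle|>t\big). \tag{2}$$

*For every orthogonal projection $P$,*

$$\sum_vw_v|Pv|^2=\operatorname{rank}P. \tag{3}$$

*Proof.* Assume $a\neq0$, and let $\varphi(s)=\operatorname{sgn}(s)(|s|-t/2)_+$. Apply the divergence theorem to the field $\varphi(\langle a,x\rangle)a$, and average the terms for $v$ and $-v$. This gives

$$|a|^2\int_V\varphi'(\langle a,x\rangle)\,dx=\sum_v\frac{\langle a,v\rangle}{2|v|}\int_{F_v}\big[\varphi(\langle a,x\rangle)-\varphi(\langle a,x-v\rangle)\big]\,d\mathcal H^{n-1}(x).$$

The function $\varphi$ is nondecreasing and $|\varphi(s)-s|\le t/2$. Hence $d\,(\varphi(s)-\varphi(s-d))\ge|d|(|d|-t)_+$ for all real $s,d$, which proves (2).

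For $t=0$ the displayed identity reads $\sum_vw_v\langle a,v\rangle^2=|a|^2$. Summing over an orthonormal basis of the range of $P$ gives (3). ∎

## 3. Construction of the lattice

### Parameters

Fix a universal constant $\varepsilon_*>0$, small enough for the estimates below. For $n<\varepsilon_*^{-300}$ the cube proves Theorem 1, so assume $n\ge\varepsilon_*^{-300}$. Define $\varepsilon_1>\dots>\varepsilon_{L+1}$ by

$$\varepsilon_L=n^{-1/300},\qquad\varepsilon_{k+1}=\varepsilon_k^{3/2},$$

where $L\ge1$ is maximal subject to $\varepsilon_1\le\varepsilon_*$. Then $\varepsilon_1>\varepsilon_*^{3/2}$ and $\sum_k\varepsilon_k\le1$.

For $1\le k\le L$ set

$$\eta_k=\varepsilon_k^4,\qquad\sigma_k=\varepsilon_k^{24},\qquad m_k=\lceil\varepsilon_k^{200}n\rceil,\qquad N_k=\lceil\varepsilon_k^{210}n\rceil .$$

For $1\le k\le L+1$ set $R_k=\varepsilon_k^{130}\sqrt n$. The exponents are not optimized.

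For $k\le L$ we have $n\ge\varepsilon_k^{-300}$. So each ceiling costs at most a factor 2, and $m_k\ge\varepsilon_k^{-100}\ge k$. Put $\sigma_0=1$ and $m_0=n-\sum_{k=1}^Lm_k\ge n/2$. Sums over scales stop at $L$. For $1\le k\le L$,

$$\sigma_k\le\varepsilon_k^8\sigma_{k-1},\qquad\sum_{j>k}m_j\le m_k. \tag{4}$$

Split $\{1,\dots,n\}$ into consecutive intervals $I_0,\dots,I_L$, called *blocks*, with $|I_k|=m_k$. Let $\Pi_k$ be the coordinate projection onto $I_k$, and let $P_k=\Pi_0+\dots+\Pi_k$. Put $s_i=\sigma_k$ for $i\in I_k$, and define

$$\Sigma=\operatorname{diag}(s_1,\dots,s_n),\qquad\Gamma=\Sigma\mathbb Z^n .$$

### The matrices

For $1\le k\le L$ define an $n\times n$ matrix $H_k$ by

$$H_k(i,i')=\begin{cases}\eta_k\,e^{-\varepsilon_k^2(i-i')^2}&\text{if }i,i'\in I_j\text{ for some }j<k,\\0&\text{otherwise.}\end{cases}$$

It is positive semidefinite, because the Gaussian is a positive definite function. Its row sums give $\|H_k\|\le\eta_k(1+\sqrt\pi/\varepsilon_k)\le2\varepsilon_k^3$. Therefore

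$$\sum_{j\ge1}\|H_j\|\le\frac34,\qquad\sum_{j>k}\|H_j\|\le4\varepsilon_k^{9/2}\le\frac{\eta_k}{16}. \tag{5}$$

Let $D=(I-\sum_kH_k)^{1/2}$. This matrix is block diagonal, with $\|D\|\le1$ and $\|D^{-1}\|\le2$.

Let $G_1,\dots,G_L$ be independent random $n\times n$ matrices. The rows of $G_k$ outside $I_k$ are zero, and its other entries are independent centered Gaussians of variance $1/m_k$. Set

$$B=D+\sum_{k=1}^LG_kH_k^{1/2}.$$

The term $G_kH_k^{1/2}$ depends only on the blocks before $I_k$ and takes values in the block $I_k$. Thus $B$ is block lower triangular and invertible, and

$$P_kB=P_kBP_k,\qquad P_kB\Pi_k=D\Pi_k .$$

Finally, define $U$ by

$$Ue_i=\sum_{r=0}^{100}(-1)^r\binom{100}{r}e_{i+r},$$

omitting the terms for which $i+r$ is outside the block of $i$. This is a triangular integer matrix with unit diagonal, so $U\mathbb Z^n=\mathbb Z^n$. It commutes with $\Sigma$, and $\|U\|\le2^{100}$.

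**Lemma 4.** *The matrices $G_k$ can be chosen so that the following hold for all $1\le k\le L$.*

*(a) $\|BU\|\le C$.*

*(b) If $u=P_ku$ is $N_k$-sparse, then*

$$(1-\eta_k/8)|u|^2\le|P_kBu|^2\le(1+\eta_k/16)|u|^2 .$$

*(c) If $u=P_{k-1}u$ is $N_k$-sparse and has nonnegative coordinates, then*

$$|P_{k-1}Bu|^2\le(1-15\eta_k/16)|u|^2 .$$

*Proof.* For (a), we first estimate the Hilbert–Schmidt norm

$$\|H_k^{1/2}U\|_{\rm HS}^2=\sum_i\langle Ue_i,H_kUe_i\rangle .$$

Only indices in $I_0\cup\dots\cup I_{k-1}$ contribute. If such an index is not among the last 100 of its block, its term is

$$\eta_k\sum_{r,r'=0}^{100}(-1)^{r+r'}\binom{100}{r}\binom{100}{r'}e^{-\varepsilon_k^2(r-r')^2}.$$

The sum is a finite difference of $e^{-t^2}$ of order 200 and step $\varepsilon_k$, so the term is at most $C\eta_k\varepsilon_k^{200}$. There are at most $100k$ other terms, each at most $4^{100}\eta_k$. Hence

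$$\|H_k^{1/2}U\|_{\rm HS}^2\le C\eta_k(\varepsilon_k^{200}n+k)\le Cm_k\eta_k .$$

Chevet's inequality (see [V]) gives $\mathbb E\|G_kM\|\le C(\|M\|+\|M\|_{\rm HS}/\sqrt{m_k})$ for every fixed matrix $M$. Therefore

$$\mathbb E\|BU\|\le2^{100}+C\sum_k(\varepsilon_k^{3/2}+\varepsilon_k^2)\le C .$$

By Markov's inequality, (a) holds with probability at least $3/4$.

For (b) and (c), fix $k$, an index $l\in\{k-1,k\}$, and a unit vector $u=P_lu$. The random variable $f=|P_lBu|$ satisfies

$$\mathbb Ef^2=|Du|^2+\sum_{1\le j\le l}\langle u,H_ju\rangle=1-\sum_{j>l}\langle u,H_ju\rangle. \tag{6}$$

It is an $m_k^{-1/2}$-Lipschitz function of the underlying standard Gaussian variables. In particular, $|\mathbb Ef-(\mathbb Ef^2)^{1/2}|\le m_k^{-1/2}\le\eta_k/200$. Since $\mathbb Ef^2\le1$, Gaussian concentration gives

$$\mathbb P\big(|f^2-\mathbb Ef^2|>\eta_k/32\big)\le\mathbb P\big(|f-\mathbb Ef|>\eta_k/200\big)\le2e^{-c\eta_k^2m_k}.$$

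For each support of size $N_k$ in $I_0\cup\dots\cup I_l$, take a $1/4$-net of the corresponding unit sphere with at most $9^{N_k}$ points. The maximum absolute value of a quadratic form on the sphere is at most twice its maximum absolute value on the net. The total number of net points is at most $\exp(CN_k\log(1/\varepsilon_k))$, while

$$N_k\le2\varepsilon_k^2\,\eta_k^2m_k,\qquad\eta_k^2m_k\ge\varepsilon_k^{-92}.$$

For small $\varepsilon_*$, a union bound therefore shows that with probability at least $3/4$,

$$\big||P_lBu|^2-\mathbb E|P_lBu|^2\big|\le\frac{\eta_k}{16}|u|^2$$

for all $k$, both values of $l$, and all $N_k$-sparse $u=P_lu$.

Taking $l=k$ and using (5) and (6) gives (b). For $u$ as in (c) we have $\langle u,H_ku\rangle\ge\eta_k|u|^2$, since $H_k$ has nonnegative entries. Taking $l=k-1$ then gives (c). ∎

Fix such a choice. From now on $\Lambda=B\Gamma$, and $V$ and $w_v$ are as in Section 2. The rest of the proof of Theorem 1 is deterministic.

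## 4. Short vectors have small facets

Fix $k\in\{1,\dots,L\}$. For $i\in I_0\cup\dots\cup I_k$ define

$$a_i=P_kBe_i,\qquad t_i=(1-\eta_k/4)s_i .$$

By Lemma 4(b), $|a_i|^2\le2$.

**Lemma 5.** *For every $x\in V$, at most $3m_k$ indices $i\in I_0\cup\dots\cup I_k$ satisfy $2|\langle a_i,x\rangle|>t_i$.*

*Proof.* Put $\Delta=\frac14\sum_{j\ge k}\sigma_j^2m_j$. By (4), $2\Delta\le\sigma_k^2m_k$.

Let $u\in P_{k-1}\Gamma$. We extend $u$ to a vector $u'\in\Gamma$ with $P_{k-1}u'=u$ by successive rounding, as in Babai's algorithm [B]. Suppose that $j\ge k$ and that $P_{j-1}u'$ has been chosen. Then

$$\Pi_j(x-Bu')=D(y_j-\Pi_ju'),\qquad\text{where }y_j=D^{-1}\Pi_j(x-BP_{j-1}u').$$

Choose $\Pi_ju'$ by rounding each coordinate of $y_j$ to $\sigma_j\mathbb Z$. This gives $|\Pi_j(x-Bu')|^2\le\sigma_j^2m_j/4$.

Write $b=P_{k-1}Bu$ and $b'=\Pi_kBu$. Since $x\in V$,

$$|x|^2\le|x-Bu'|^2\le|P_{k-1}x-b|^2+\Delta .$$

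Hence $2\langle x,b\rangle\le|b|^2+\Delta$. The case $u=0$ also shows that $|\Pi_kx|^2\le\Delta$. More precisely, the last display gives $2\langle x,b\rangle+|\Pi_kx|^2\le|b|^2+\Delta$. Adding the inequality $2\langle x,b'\rangle\le2|\Pi_kx|^2+\frac12|b'|^2$, we obtain

$$2\langle x,P_kBu\rangle\le|b|^2+\tfrac12|b'|^2+2\Delta=\tfrac12|P_{k-1}Bu|^2+\tfrac12|P_kBu|^2+2\Delta. \tag{7}$$

Suppose that $2\langle a_i,x\rangle>t_i$ for all $i$ in a set $S\subset I_0\cup\dots\cup I_{k-1}$ of size $N_k$. Take $u=\sum_{i\in S}s_ie_i$. Then (7) and Lemma 4(b),(c) give

$$(1-\eta_k/4)|u|^2<2\langle x,P_kBu\rangle\le(1-7\eta_k/16)|u|^2+\sigma_k^2m_k .$$

Since $|u|^2\ge\sigma_{k-1}^2N_k$, it follows from (4) that $\frac3{16}\eta_kN_k<\varepsilon_k^{16}m_k$. This implies $\frac3{16}\varepsilon_k^{214}<2\varepsilon_k^{216}$, which is false for small $\varepsilon_*$.

The same argument applies to $-x\in V$. Counting all of $I_k$ as exceptional, we find at most $2N_k+m_k\le3m_k$ exceptional indices. ∎

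**Lemma 6.** *If $u\in\Gamma$ and $|Bu|\le R_k$, then $P_ku$ is $N_k$-sparse.*

*Proof.* Every nonzero coordinate of a vector in $P_k\Gamma$ has absolute value at least $\sigma_k$. If such a vector has length at most $12R_k$, its support has size at most

$$144R_k^2/\sigma_k^2=144\varepsilon_k^{212}n\le N_k .$$

It is then $N_j$-sparse for every $1\le j\le k$. So it suffices to prove $|P_ju|\le2R_k$ for $j=0,\dots,k$, which we do by induction.

For $j=0$, use $P_0Bu=DP_0u$. Now let $1\le j\le k$ and assume $|P_{j-1}u|\le2R_k$. Then $P_{j-1}u$ is $N_j$-sparse, so Lemma 4(b) gives $|P_jBP_{j-1}u|\le4R_k$. From

$$D\Pi_ju=P_jBu-P_jBP_{j-1}u$$

we get $|\Pi_ju|\le10R_k$, and hence $|P_ju|\le12R_k$. Thus $P_ju$ is also $N_j$-sparse. Lemma 4(b) now improves the bound to $|P_ju|\le2|P_jBu|\le2R_k$. ∎

**Proposition 7.** *For $1\le k\le L$,*

$$\sum_{|v|\le R_k}w_v|v|^2\le\frac{49\,m_k}{\eta_k}.$$

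*Proof.* Let $v=Bu\in\Lambda$ with $|v|\le R_k$, and put $d_i=\langle a_i,v\rangle$. We claim that

$$\sum_{i\in I_0\cup\dots\cup I_k}|d_i|\,(|d_i|-t_i)_+\ge\frac{\eta_k}8|P_kv|^2. \tag{8}$$

Let $\bar u=P_ku$. If $\bar u=0$, then $P_kv=0$ and there is nothing to prove. Otherwise let $S$ be the support of $\bar u$, and let $\delta=(\sum_{i\in S}d_i^2)^{1/2}$. By Cauchy–Schwarz, Lemma 6 and Lemma 4(b),

$$\delta|\bar u|\ge\sum_{i\in S}d_iu_i=|P_kv|^2\ge(1-\eta_k/8)|\bar u|^2 .$$

For $i\in S$ we have $|u_i|\ge s_i$. The left side of (8) is therefore at least

$$\sum_{i\in S}|d_i|\big(|d_i|-(1-\eta_k/4)|u_i|\big)\ge\delta\big(\delta-(1-\eta_k/4)|\bar u|\big)\ge\frac{\eta_k}8\,\delta|\bar u|\ge\frac{\eta_k}8|P_kv|^2 .$$

This proves (8).

Multiply (8) by $w_v$ and sum over $|v|\le R_k$. By (2) and Lemma 5,

$$\frac{\eta_k}8\sum_{|v|\le R_k}w_v|P_kv|^2\le\sum_i|a_i|^2\,\mathbb P\big(2|\langle a_i,X\rangle|>t_i\big)\le6m_k .$$

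Finally, (3) and (4) give $\sum_vw_v|(I-P_k)v|^2=\sum_{j>k}m_j\le m_k$. Combining the two estimates proves the proposition. ∎

*Proof of Theorem 1.* Let $u\in\Gamma$ be nonzero. Looking at its first nonzero block shows that

$$|Bu|\ge\sigma_L/2>\varepsilon_L^{45}=R_{L+1}.$$

So each nonzero $v\in\Lambda$ satisfies either $|v|>R_1$, or $R_{k+1}<|v|\le R_k$ for some $1\le k\le L$. By (3) and Proposition 7,

$$\sum_vw_v|v|\le\frac n{R_1}+\sum_{k=1}^L\frac{49\,m_k}{\eta_kR_{k+1}}\le\Big(\varepsilon_1^{-130}+98\sum_{k=1}^L\varepsilon_k^{200-4-195}\Big)\sqrt n\le(\varepsilon_*^{-195}+98)\sqrt n. \tag{9}$$

Let $A=B\Sigma U=BU\Sigma$. Then $A\mathbb Z^n=\Lambda$, and $\|A\|\le C$ by Lemma 4(a). The centrally symmetric convex polytope $K=A^{-1}V$ tiles $\mathbb R^n$ by $\mathbb Z^n$, so it has volume 1.

If $\mathbb B$ is the Euclidean unit ball, then $A(K+r\mathbb B)\subset V+r\|A\|\mathbb B$. Comparing volumes to first order in $r$ gives

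$$\operatorname{Per}(K)=\frac{\operatorname{Per}(K)}{\operatorname{vol}(K)}\le\|A\|\,\frac{\operatorname{Per}(V)}{\operatorname{vol}(V)} .$$

By (1) and (9), the right side is $O(\sqrt n)$. ∎

## 5. The upper bound in Theorem 2

We use the density from [KORW], but choose among its translates with exponential clocks, as in [BNS]. On $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ let

$$\psi(x)=\prod_{i=1}^n2\cos^2(\pi x_i),\qquad\text{so that}\qquad\int\psi=1,\qquad\int\psi\,|\nabla\log\psi|^2=4\pi^2n .$$

Let $M\ge n+2$. Take independent uniform points $y_1,\dots,y_M\in[0,1)^n$ and independent exponential variables $E_1,\dots,E_M$ of mean 1. Put $\psi_j=\psi(\cdot-y_j)$. Almost surely, at most $n$ of the functions $\psi_j$ vanish at any one point. Thus

$$h_j=\frac{\psi_j}{\max_{l\ne j}\psi_l/E_l}$$

is a Lipschitz function on $\mathbb T^n$, and it does not depend on $E_j$.

Almost surely the sets $S_j=\{h_j>E_j\}$ partition $\mathbb T^n$ up to a null set. The closure of $S_j$ avoids the zeros of $\psi_j$, so $S_j$ lifts into $y_j+(-\frac12,\frac12)^n$ with the same perimeter. The union $\Omega$ of these lifts is a tile, and $\operatorname{Per}(\Omega)\le\sum_j\operatorname{Per}(S_j)$. Integrating first over $E_j$, the coarea formula gives

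$$\mathbb E\operatorname{Per}(S_j)=\mathbb E\int_{\mathbb T^n}e^{-h_j}|\nabla h_j| .$$

Condition on the points $y_l$, and fix $x$ at which all $\psi_l$ are positive. At $x$, write $Z=\sum_l\psi_l$, $p_l=\psi_l/Z$ and $g_l=\nabla\log\psi_l$. Then $h_j=\psi_j\tau$, where $\tau=\min_{l\ne j}E_l/\psi_l$. The joint density of $\tau$ and the minimizing index $l$ is $\psi_le^{-(Z-\psi_j)\tau}$. When that index is $l$, we have $\nabla h_j=h_j(g_j-g_l)$. The conditional expectation of $e^{-h_j}|\nabla h_j|$ is therefore

$$\sum_{l\ne j}|g_j-g_l|\int_0^\infty\psi_j\psi_l\,\tau e^{-Z\tau}\,d\tau=\sum_lp_jp_l|g_j-g_l| .$$

Also $\sum_{j,l}p_jp_l|g_j-g_l|^2\le2\sum_jp_j|g_j|^2$. By Cauchy–Schwarz, the bound $p_j\le\psi_j/(Z-\psi_j)$, and independence,

$$\big(\mathbb E\operatorname{Per}(\Omega)\big)^2\le2\,\mathbb E\int_{\mathbb T^n}\sum_jp_j|g_j|^2\le8\pi^2n\cdot\frac M{M-1}\,\mathbb E\big[\bar Y_{M-1}^{-1}\big].$$

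Here $\bar Y_r$ is the average of $r$ independent copies of $Y=\psi(y_1)$.

Almost surely $\bar Y_r\to1$. For $r\ge8$, the AM–GM and Jensen inequalities give

$$\mathbb E\bar Y_r^{-2}\le(\mathbb EY^{-2/r})^r\le(\mathbb EY^{-1/4})^8<\infty .$$

By uniform integrability, $\mathbb E\bar Y_r^{-1}\to1$. Letting $M\to\infty$ proves $\mathsf A(n)\le2\sqrt2\,\pi\sqrt n$. ∎

## 6. The lower bound in Theorem 2

Let $\gamma_\sigma$ be the density of $N(0,\sigma^2I)$ in the relevant dimension. We first bound the perimeter of a tile in terms of $p=\mathbf 1_\Omega*\gamma_\sigma$. We then use the lattice $\mathbb Z^n$ to show that $p$ is typically exponentially small, with the sharp exponent.

### From perimeter to Gaussian smoothing

Let $\Phi$ be the standard normal distribution function. For $s\ge1$, let $\mathfrak m(s)$ be the mean of the law with distribution function $\Phi^s$. The function $\mathfrak m$ is increasing and $\mathfrak m(1)=0$. At an integer $s$ it is the expected maximum of $s$ independent standard Gaussians, so $\mathfrak m(s)\sim\sqrt{2\log s}$ as $s\to\infty$.

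The next lemma and its proof are due to Novaga and Song [NS], who state it for convex tiles. We include the argument because we need it without convexity.

**Lemma 8.** *If $\Omega$ is a tile of finite perimeter and $p=\mathbf 1_\Omega*\gamma_\sigma$, then*

$$\operatorname{Per}(\Omega)\ge\frac{\sqrt2}\sigma\int_{\mathbb R^n}p\,\mathfrak m(1/p).$$

*Proof.* Write $\operatorname{Per}_\gamma$ for perimeter weighted by the standard Gaussian density. We use the Gaussian multi-bubble theorem of Milman and Neeman [MN]: among partitions of $\mathbb R^d$ into $2\le r\le d+1$ cells of prescribed positive Gaussian measures $v_1,\dots,v_r$, the sum of the Gaussian perimeters is minimized by the Voronoi cells of $r$ equidistant points.

Taking a product with a Euclidean space changes neither measures nor perimeters, so we may assume $d\ge r$. After a rotation, the minimizing cells have the form

$$C_i=\{x:x_i+b_i=\max_{j\le r}(x_j+b_j)\}.$$

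Their outer normals are $(e_j-e_i)/\sqrt2$. Gaussian integration by parts therefore gives $\operatorname{Per}_\gamma(C_i)=\sqrt2\,\mathbb E[\xi_i\mathbf 1_{C_i}(\xi)]$, where $\xi$ is a standard Gaussian vector.

Let $I$ be the index with $\xi\in C_I$. Let $J$ be the index minimizing $-\log\Phi(\xi_i)/v_i$. These variables are independent exponentials with rates $v_i$. Hence $\mathbb P(J=i)=v_i$, and given $J=i$, the variable $\xi_i$ has distribution function $\Phi^{1/v_i}$. Since $\xi_I+b_I\ge\xi_J+b_J$ and $\mathbb Eb_I=\mathbb Eb_J$, we have $\mathbb E\xi_I\ge\mathbb E\xi_J$. So every partition $(S_i)$ with measures $(v_i)$ satisfies

$$\sum_i\operatorname{Per}_\gamma(S_i)\ge\sqrt2\sum_iv_i\,\mathfrak m(1/v_i). \tag{10}$$

This extends to countable partitions. Merge all but finitely many cells, use subadditivity of perimeter, discard the nonnegative term of the merged cell on the right, and pass to the limit.

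Apply (10) to the cells $(\Omega+z-y)/\sigma$ for $z\in\mathbb Z^n$. Their Gaussian measures are $p(y-z)$. Their Gaussian perimeters are

$$\sigma\int_{\partial^*\Omega}\gamma_\sigma(x+z-y)\,d\mathcal H^{n-1}(x),$$

where $\partial^*\Omega$ is the reduced boundary. Integrating over $y\in[0,1)^n$ proves the lemma. ∎

### A smoothing inequality that tensorizes

For measurable $f:\mathbb R\to[0,\infty]$, let $Tf(x)=\sum_{z\in\mathbb Z}f(x+z)$. Comparing smoothing with periodization is an $L^q$ analogue of the method of Dinur and Steurer [DS] for parallel repetition. The sharp constant appears in the limit $q\downarrow1$.

**Lemma 9.** *Fix $q>1$ and $0<\omega<\pi$. For all sufficiently small $\sigma>0$, every measurable $f\ge0$ on $\mathbb R$ satisfies*

$$\int_{\mathbb R}(f*\gamma_\sigma)^q\le\lambda\int_0^1(Tf)^q,\qquad\text{where }\lambda=\exp\Big(-\frac{2(q-1)\omega^2\sigma^2}q\Big).$$

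*Proof.* We first reduce to functions supported on $[-\frac12,\frac12]$. We may assume $0<\int_0^1(Tf)^q<\infty$, which implies $f\in L^q(\mathbb R)$. Choose $g\ge0$ of norm 1 in $L^{q/(q-1)}$ with

$$\|f*\gamma_\sigma\|_q=\int f\,(g*\gamma_\sigma).$$

The function $g*\gamma_\sigma$ is positive and continuous, and it tends to 0 at infinity. For $x\in[0,1)$, let $z(x)$ be the least integer $z$ maximizing $(g*\gamma_\sigma)(x+z)$. Define $\tilde f(x+z(x))=Tf(x)$, and let $\tilde f=0$ elsewhere. Then $\tilde f$ vanishes outside a set of measure 1, and $\|\tilde f\|_q=\|Tf\|_{L^q[0,1]}$.

Let $\sharp$ denote symmetric decreasing rearrangement. By the Riesz rearrangement inequality [LL],

$$\|f*\gamma_\sigma\|_q\le\int\tilde f\,(g*\gamma_\sigma)\le\int\tilde f^\sharp\,(g^\sharp*\gamma_\sigma)\le\|\tilde f^\sharp*\gamma_\sigma\|_q .$$

So it suffices to prove $\int(f*\gamma_\sigma)^q\le\lambda\int f^q$ for $f\ge0$ supported on $[-\frac12,\frac12]$.

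Fix $\theta\in(\omega,\pi)$. Choose a smooth compactly supported function $u$ that equals $\frac2q\log\cos(\theta x)$ in a neighborhood of $[-\frac12,\frac12]$, and put $\phi=e^u$. Hölder's inequality gives

$$(f*\gamma_\sigma)^q\le(\phi*\gamma_\sigma)^{q-1}\,\big((f^q\phi^{1-q})*\gamma_\sigma\big).$$

Integrating, we obtain

$$\int(f*\gamma_\sigma)^q\le\int f^q\,\Theta,\qquad\text{where }\Theta=\phi^{1-q}\,\big[(\phi*\gamma_\sigma)^{q-1}*\gamma_\sigma\big].$$

The function $\phi$ is bounded away from zero and has bounded derivatives of every order. Taylor expansion therefore gives, uniformly on $\mathbb R$,

$$\Theta=1+\frac{\sigma^2}2\Big[(q-1)\frac{\phi''}\phi+\frac{(\phi^{q-1})''}{\phi^{q-1}}\Big]+O(\sigma^4)=1+\frac{(q-1)\sigma^2}2\big(2u''+q(u')^2\big)+O(\sigma^4).$$

The implied constant depends only on $q$ and $u$. On $[-\frac12,\frac12]$,

$$2u''+q(u')^2=\frac{4\theta^2}q\big(\tan^2(\theta x)-\sec^2(\theta x)\big)=-\frac{4\theta^2}q .$$

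Since $\theta>\omega$, we have $\Theta\le\lambda$ on this interval for all sufficiently small $\sigma$. ∎

*Proof of the lower bound in Theorem 2.* Fix $q,\omega,\sigma$ as in Lemma 9, independently of $n$. Let $\Omega\subset\mathbb R^n$ be a tile of finite perimeter, and let $p=\mathbf 1_\Omega*\gamma_\sigma$.

Let $Q_i$ and $T_i$ denote Gaussian convolution and periodization in the $i$-th coordinate. Operators in different coordinates commute on nonnegative functions. On $[0,1)^j\times\mathbb R^{n-j}$ define

$$f_j=T_1\cdots T_j\,Q_{j+1}\cdots Q_n\mathbf 1_\Omega .$$

Lemma 9, applied in the $j$-th coordinate, gives $\int f_{j-1}^q\le\lambda\int f_j^q$. We have $f_0=p$, and $f_n=1$ almost everywhere because $\Omega$ is a tile. Hence

$$\int_{\mathbb R^n}p^q\le\lambda^n .$$

Put $\alpha=2\omega^2\sigma^2/q^2$, so that $\lambda=e^{-q(q-1)\alpha}$. Then

$$\int_{\{p>e^{-\alpha n}\}}p\le e^{(q-1)\alpha n}\int p^q\le e^{-(q-1)^2\alpha n}.$$

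Since $\int p=1$ and $\mathfrak m$ is nonnegative and increasing, Lemma 8 gives

$$\operatorname{Per}(\Omega)\ge\frac{\sqrt2}\sigma\big(1-e^{-(q-1)^2\alpha n}\big)\,\mathfrak m(e^{\alpha n}).$$

The right side does not depend on $\Omega$. Therefore

$$\liminf_{n\to\infty}\frac{\mathsf A(n)}{\sqrt n}\ge\frac{\sqrt2}\sigma\sqrt{2\alpha}=\frac{2\sqrt2\,\omega}q .$$

Letting $\omega\uparrow\pi$ and $q\downarrow1$ completes the proof. ∎

## 7. Remaining questions

The constant in Theorem 1 is very large. We do not know whether convex tiles can attain the constant $2\sqrt2\,\pi$ of Theorem 2.

By Cauchy's formula, the hyperplane projections of our convex tile have bounded volume on average. We do not know whether all of them can be bounded simultaneously. For the largest projection, the best bound remains the $O(\sqrt{\log n})$ of [NS].

## References

[AK] N. Alon and B. Klartag, Economical toric spines via Cheeger's inequality, *J. Topol. Anal.* 1 (2009), 101–111.

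[B] L. Babai, On Lovász' lattice reduction and the nearest lattice point problem, *Combinatorica* 6 (1986), 1–13.

[BM] M. Braverman and D. Minzer, Optimal tiling of the Euclidean space using permutation-symmetric bodies, *CCC 2021*; arXiv:2011.04071.

[BNS] N. Buchbinder, J. Naor and R. Schwartz, Simplex partitioning via exponential clocks and the multiway cut problem, *STOC 2013*.

[DS] I. Dinur and D. Steurer, Analytical approach to parallel repetition, *STOC 2014*.

[ES] A. L. Efros and B. I. Shklovskii, Coulomb gap and low temperature conductivity of disordered systems, *J. Phys. C* 8 (1975), L49–L51.

[FKO] U. Feige, G. Kindler and R. O'Donnell, Understanding parallel repetition requires understanding foams, *CCC 2007*.

[KORW] G. Kindler, R. O'Donnell, A. Rao and A. Wigderson, Spherical cubes and rounding in high dimensions, *FOCS 2008*.

[LL] E. H. Lieb and M. Loss, *Analysis*, 2nd ed., American Mathematical Society, 2001.

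[MN] E. Milman and J. Neeman, The Gaussian double-bubble and multi-bubble conjectures, *Ann. of Math.* 195 (2022), 89–206.

[NR] A. Naor and O. Regev, An integer parallelotope with small surface area, *J. Funct. Anal.* 285 (2023); arXiv:2301.02862.

[NS] M. Novaga and L. Song, Asymptotic isoperimetry for parallelohedra, arXiv:2611.34898 (2026).

[R] R. Raz, A counterexample to strong parallel repetition, *SIAM J. Comput.* 40 (2011), 771–777.

[V] R. Vershynin, *High-Dimensional Probability*, Cambridge University Press, 2018.
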